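\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bL}{\mathbb L}
\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\wH}{\widetilde H}
\newcommand{\ra}{\rightarrow}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\Br}{\operatorname{Br}}
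\newcommand{\disc}{\operatorname{disc}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Quot}{\operatorname{Quot}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tr}{\operatorname{Tr}}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{exam}[prop]{Example}
\numberwithin{equation}{section}

\title[Kuznetsov's conjecture in discriminant $24$]{Kuznetsov's conjecture for cubic fourfolds of discriminant $24$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Which cubic fourfolds of discriminant $24$ are rational? Write $\cC_d$ for the divisor of smooth complex cubic fourfolds that are special of discriminant $d$ \cite{Has00}. A cubic fourfold has an \emph{associated K3 surface} if its transcendental lattice is Hodge isometric, up to sign and Tate twist, to that of a projective K3 surface. This happens exactly when its Kuznetsov component is the derived category of a K3 surface \cite{AT,BLMNPS}. Kuznetsov conjectured that these are the rational cubic fourfolds \cite{Kuz}.

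Gu\'er\'e \cite{Gue}, building on \cite{KKPY,OAI}, has shown that the condition is necessary for rationality. It is sufficient on $\cC_{14},\cC_{26},\cC_{38}$, and $\cC_{42}$ \cite{BD,RS1,RS2}, but according to the preprint \cite{OAI} it is not sufficient in general. Singh has proved the conjecture on $\cC_8$ \cite{Sin}. A cubic in $\cC_{24}$ determines a K3 surface $S$ of degree six and a class $\alpha\in\Br(S)[2]$, and Hassett proved that the cubic is rational when $\alpha=0$ \cite[Th.~2.1]{Has24}. His criterion misses the cubics that have an associated K3 surface although $\alpha\neq0$. These fill infinitely many loci of codimension two.

We prove that they are rational too: \emph{every cubic fourfold of discriminant $24$ with an associated K3 surface is rational.} Together with Gu\'er\'e's theorem, this proves Kuznetsov's conjecture on all of $\cC_{24}$; see Theorem~\ref{theo:main}.

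\

Section~\ref{sect:dP} constructs a fourfold $Y(S,\alpha,\ell)$, fibered in sextic del Pezzo surfaces, from a twisted sextic K3 surface and a trisecant line $\ell$. It also shows that the birational type of this fourfold is compatible with specialization. Section~\ref{sect:Hodge} states the main theorem and reduces it to three results on very general K3 surfaces. These are proved in Sections~\ref{sect:syn}, \ref{sect:13}, and \ref{sect:twist}.

The argument runs as follows. A very general sextic K3 surface carries three types of nonzero classes $\alpha$. For the first type, $Y(S,\alpha,\ell)$ is birational to a cubic of discriminant $24$; we see this by writing the cubic as a difference of two symmetric determinants. For the second type it is rational; here we use Mukai's model of K3 surfaces of genus thirteen. For the third type, a Fourier--Mukai transform gives it a second del Pezzo fibration, attached to another twisted K3 surface. When the Picard rank jumps, classes of different types can specialize to the same class, and the three results combine to give rationality.

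The division into three cases follows Singh's treatment of $\cC_8$, which uses quadric surface bundles and work of Galluzzi and van Geemen \cite{GvG}. The idea of taking a Weil restriction over the space of trisecant lines comes from questions in \cite[\S\S3.3, 5.3]{Has24}. Degenerate trivectors in seven variables and nodal intersections of two quadrics appear in work on Peskine sixfolds of discriminant $24$ \cite{BS,BF,BFFM,Ohm}; that geometry suggested the linear algebra of Sections~\ref{sect:syn} and \ref{sect:13}.

\section{Sextic del Pezzo fibrations}\label{sect:dP}
Outside \S\ref{subsect:index} we work over $\bC$. Birational equivalence is denoted by $\sim$.

\subsection{Surfaces with a point of degree two}\label{subsect:index}
Let $L/K$ be a cubic extension of fields of characteristic zero and $C$ a smooth conic over $L$. The Weil restriction $R=\mathbf R_{L/K}C$ is a form of $(\bP^1)^3$. A \emph{pair} on $R$ is a reduced $K$-subscheme of length two whose geometric points differ in all three coordinates. A \emph{model} for $(L,C)$ is a smooth divisor of type $(1,1,1)$ in $R$, defined over $K$, that contains a pair. It is a sextic del Pezzo surface.

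The next lemma is part of the birational theory of such surfaces \cite{KY}; we give a direct proof.

\begin{lemm}\label{lemm:models}
Any two models for $(L,C)$ are birational over $K$. They are rational if $C\simeq\bP^1_L$.
\end{lemm}
\begin{proof}
Given a pair $\mathfrak p$, choose coordinates over $\bar K$ in which it consists of $(0,0,0)$ and $(\infty,\infty,\infty)$. The irreducible curves of tridegree $(1,1,1)$ through $\mathfrak p$ are the general fibers of $(t_1,t_2,t_3)\mapsto[t_1:t_2:t_3]$. They are parametrized by a surface $Y_{\mathfrak p}$ defined over $K$. A model through $\mathfrak p$ has equation $\sum b_it_i+\sum c_it_jt_k=0$ with $b,c\neq0$. It meets the general curve in one further point, so it is birational to $Y_{\mathfrak p}$.

The translates of $\mathfrak p$ under $\Aut(C)(L)$ are Zariski dense in $\Sym^2R$. Given a second pair $\mathfrak q$, choose a general such translate $\mathfrak r$. There are models containing $\mathfrak p\cup\mathfrak r$ and $\mathfrak q\cup\mathfrak r$, whence $Y_{\mathfrak p}\sim Y_{\mathfrak r}\sim Y_{\mathfrak q}$. For $C=\bP^1_L$ and $\mathfrak p=\{0,\infty\}$ we have $Y_{\mathfrak p}\sim\bP(L)=\bP^2_K$.
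\end{proof}

We will recognize models in the following form.

\begin{lemm}\label{lemm:quartic}
Let $W\subset\bP^4_K$ be a smooth intersection of two quadrics, containing two skew lines whose union is defined over $K$. Suppose a closed point of the pencil with residue field $L$ is a cone whose vertex is outside the span of the lines. Let $C$ parametrize the ruling of this cone that contains the planes joining the vertex to the two lines. Then $W$ is birational to a model for $(L,C)$.
\end{lemm}
\begin{proof}
Contract the two lines to obtain a sextic del Pezzo surface. The three conjugate rulings cut out pencils of conics on $W$ that have degree zero on both lines. They are therefore the three conic fibrations of the sextic surface, and they embed it in $R$ as a divisor of type $(1,1,1)$. The images of the lines form a pair, because $W$ has no curves of square less than $-1$.
\end{proof}

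\subsection{Fourfolds from twisted K3 surfaces}\label{subsect:Y}
Call a quasi-polarized K3 surface $(S,f)$ of degree six \emph{good} if $f$ embeds it as a cubic section of a smooth quadric $Q\subset\bP^4$. The lines of $Q$ are parametrized by $F_1(Q)\simeq\bP^3$. Those meeting a given line $\ell$ form a plane $\Pi_\ell$, and every plane arises in this way. The incidence variety
$$Z=\{(s,\ell'):s\in\ell'\cap S\}$$
is a $\bP^1$-bundle over $S$ and has degree three over $F_1(Q)$.

Call $\ell$ \emph{good} if it meets $S$ in three distinct points and meets no line contained in $S$. A general line is good. For good $\ell$, the restriction of $Z$ to $\Pi_\ell$ is the finite flat triple cover $\Bl_{\ell\cap S}(S)\ra\bP^2$ given by projection from $\ell$.

Let $w\in H^2(S,\bZ/2\bZ)$ have image $\alpha\in\Br(S)[2]$. Put $K=\bC(\Pi_\ell)$ and $L=\bC(S)$, and let $C$ be the conic over $L$ with class $\alpha$, which exists by \cite{dJ}. We write
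$$Y(S,\alpha,\ell)$$
for any fourfold over $\Pi_\ell$ whose generic fiber is a model for $(L,C)$. Models are constructed in Proposition~\ref{prop:smooth}, and the birational type is well defined by Lemma~\ref{lemm:models}. The same lemma shows that $Y(S,0,\ell)$ is rational.

\subsection{Compactifying the Weil restriction}\label{subsect:Weil}
Let $\pi:Z\ra B$ be any finite flat triple cover of smooth varieties with curvilinear fibers, and put $\cA=\pi_*\cO_Z$. Fix an \'etale $\bP^1$-bundle on $Z$. \'Etale locally on $B$ it is the bundle of lines in a vector bundle $\cE$ with $\pi_*\cE=\cA^2$. The closures of the Weil restriction in the Grassmann bundles $\Gr(3,\pi_*\cE)$ glue to a scheme $\rho:\cR\ra B$.

\begin{lemm}\label{lemm:R}
The variety $\cR$ is smooth, and $\rho$ is flat with irreducible fibers. Its formation commutes with base changes that keep $B$ and $Z$ smooth.
\end{lemm}
\begin{proof}
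Locally $\cA=\cO_B[x]/(P)$ for a monic cubic $P$. The submodules $\mathsf M\cdot\bC[x]^2\subset\bC[x]^2$ of colength three form a smooth sixfold $\Quot$, which $\det\mathsf M$ maps to the space $\bA^3$ of monic cubics. In each fiber, the submodules with cyclic quotient form the Weil restriction, an irreducible threefold, and the others form a set of dimension at most one. So this map is flat with irreducible fibers. It remains to see that $B\times_{\bA^3}\Quot$ is smooth, for then it equals $\cR$.

The image of the differential of $\det$ at $\mathsf M$ is the ideal of $\bC[x]/(P)$ generated by the entries of $\mathsf M$. This is the unit ideal, unless $\mathsf M$ vanishes at a multiple root $x_0$ of $P$, in which case it is $(x-x_0)$. Smoothness of $Z$ then says that $P(x_0)$ has nonzero differential on $B$. Thus the two maps to $\bA^3$ are transverse.
\end{proof}

For $b\in\cA$ let $b^\#$ be its adjugate, so that $bb^\#=\Nm(b)$. The graph of multiplication by $b$ has Pl\"ucker coordinates $(1,b,b^\#,\Nm(b))$. Hence $\cR$ locally spans the projectivization of a bundle
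$$\Nm(\cE)=\cO_B\oplus\cA\oplus\cA\oplus\cO_B.$$
Where $\pi$ is \'etale, this is the tensor product of the three fibers of $\cE$. The projectivizations glue to a Severi--Brauer scheme over $B$. Assume its Brauer class vanishes, so that $\cR\subset\bP(\cW)$ for a vector bundle $\cW$, and let $H$ be the relative hyperplane class. Since $K_{\cR}+2H$ is pulled back from $B$, relative Kodaira vanishing gives
\begin{equation}\label{eqn:push}
\mathrm R\rho_*\cO(-H)=0,\qquad \mathrm R\rho_*\cO=\cO_B,\qquad \mathrm R\rho_*\cO(H)=\cW^\vee.
\end{equation}

To $v=(a,b,c,d)\in\Nm(\cE)$ attach the binary quadratic form over $\cA$
\begin{equation}\label{eqn:cube}
(ac-b^\#)X^2+(ad+2bc-\Tr(bc))XY+(db-c^\#)Y^2.
\end{equation}
For split $\cA$ these are the three classical quadratic forms of a $2\times2\times2$ array, which have a common discriminant \cite{Bha}. Their covariance extends from the \'etale locus by continuity. So there is a line bundle $\cL$ on $B$, equal to $\Nm(\det\cE)$ when $\cW=\Nm(\cE)$, such that each section $v$ of $\cW$ determines
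\begin{itemize}
\item a traceless endomorphism $\phi_v:\cE\ra\cE\otimes\pi^*\cL$, quadratic in $v$, whose square is a section $\delta(v)$ of $\cL^2$;
\item a section $v^\dagger$ of $\cW\otimes\cL$, cubic in $v$, obtained by letting $\phi_v$ act on $v$ as a derivation.
\end{itemize}
If $\cA$ is split and $\delta(v)\ne0$ then $v$ is a sum of two pure tensors, and $v^\dagger$ is proportional to their difference. The eigenlines of $\phi_v$ then form a pair, whose secant line is spanned by $v$ and $v^\dagger$.

\subsection{Specialization}

\begin{prop}\label{prop:smooth}
Let $(S_t,f_t,w_t,\ell_t)$ be a family of good K3 surfaces and good lines over a smooth variety $T$, with $w_t$ locally constant. \'Etale locally on $T$, the fourfolds $Y(S_t,\alpha_t,\ell_t)$ may be chosen to form a smooth projective family.
\end{prop}
\begin{proof}
Fix $0\in T$; we pass freely to affine \'etale neighborhoods.

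There is a $\bP^1$-bundle $\bP(\cE_0)$ on $S_0$ with class $w_0$ and $H^0(\operatorname{ad}\cE_0)=0$. If $\alpha_0=0$, take a stable vector bundle with $c_1\equiv w_0$. Otherwise take a $\bP^1$-bundle with Brauer class $\alpha_0$ \cite{dJ} and adjust $w_0$ by an elementary transformation along a smooth curve. A nonzero section of $\operatorname{ad}\cE_0$ would have constant eigenvalues, and an eigenline would split $\alpha_0$. By Serre duality $H^2(\operatorname{ad}\cE_0)=0$, so the bundle extends over the family.

Apply \S\ref{subsect:Weil} to the family of triple covers, with $B=\bP^2\times T$. Since $\Br(B)=\Br(T)$ we may assume that $\cW$ exists. By Lemma~\ref{lemm:R}, $\cR$ is smooth of relative dimension five over $T$.

For fixed $z\in Z$ the condition $\phi_v(z)=0$ has codimension at least two in $v$, because the outer coefficients of (\ref{eqn:cube}) are distinct irreducible quadrics. Over the \'etale locus it says that a pencil of $2\times2$ matrices is singular, which has codimension three. So for $k\gg0$ a general section $v$ of $\cW(k)$ has $\phi_v$ nowhere zero on the surface $Z_0$, and $\delta(v)\ne0$ on $B_0$. After shrinking $T$ the same holds on all fibers.

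Let $\Xi\ra B$ be the double cover $\zeta^2=\delta(v)$. The line subbundle $\ker(\phi_v-\zeta)$ defines a closed immersion $\Xi\hookrightarrow\cR$, which is a pair over the generic point of each $B_t$. A fiber of $\Xi$ consists either of two complementary subspaces, or of one subspace and a tangent vector to the Grassmannian of rank three. In both cases the line it spans is not contained in the Grassmannian, and so meets $\cR$ in exactly this fiber. Hence $\cI_\Xi(H)\otimes\rho^*\cO(k')$ is globally generated for $k'\gg0$.

Let $\cY$ be the zero locus of a general section. By Bertini, $\cY_0$ is smooth off $\Xi_0$. To be singular at a point where $\Xi_0$ has embedding dimension $m$ imposes $5-m$ conditions. The reduced double plane $\Xi_0$ has $m=2$ off a curve and $m\le3$ everywhere, so $\cY_0$ is smooth. Thus $\cY\ra T$ is smooth near $0$, and the generic fiber of each $\cY_t\ra\bP^2$ is a model.
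\end{proof}

For two smooth projective families over the same base, the locus where the fibers are birational is a countable union of closed subsets; see \cite{KT} and \cite[Th.~4.1.1]{NO}. We deduce:

\begin{coro}\label{coro:spec}
Consider two families of fourfolds over a smooth connected variety $T$, each either smooth and projective or as in Proposition~\ref{prop:smooth}. The locus where their members are birational is a countable union of closed subsets. If it contains the very general point then it is all of $T$.
\end{coro}

\section{Hodge theory and rationality}\label{sect:Hodge}

\subsection{Statement of results}
Let $X$ be a smooth cubic fourfold with hyperplane class $h$. Write $A(X)\subset H^4(X,\bZ)$ for the lattice of Hodge classes and $A_0(X)$ for the orthogonal complement of $h^2$ in it. Then $X$ lies in $\cC_{24}$ exactly when there is a class $\varpi\in A_0(X)$ of square $8$ with $\left<h^2,\varpi\right>$ saturated.

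\begin{theo}\label{theo:main}
For a smooth complex cubic fourfold $X$ of discriminant $24$, the following are equivalent:
\begin{enumerate}
\item $X$ is rational;
\item $A_0(X)$ contains a class $M$ with $M\cdot M\equiv2\pmod4$;
\item $X$ has an associated K3 surface.
\end{enumerate}
\end{theo}

The implication $(1)\Rightarrow(3)$ holds for all cubic fourfolds by the preprint \cite{Gue}; for the formulation with transcendental lattices see \cite[Prop.~3.13]{Sin}. We prove $(3)\Leftrightarrow(2)\Rightarrow(1)$ without using it.

Hassett's hypothesis amounts to the existence of $M\in A_0(X)$ with $M\cdot\varpi$ odd. Then $M$ or $M+\varpi$ satisfies (2). The following cubics are new.

\begin{exam}
Let $a\in\{0,2,4\}$ and $s\equiv2\pmod4$ with $s\ge18$. By \cite{Laz,Loo} there is an $18$-dimensional family of smooth cubics whose very general member has
$$A(X)=\left<3\right>\oplus\begin{pmatrix}8&a\\a&s\end{pmatrix}.$$
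These are rational by Theorem~\ref{theo:main}. All their Hodge classes pair evenly with $\varpi$, and any other divisor $\cC_d$ containing them has $d\ge3(s-2)>42$. So they are not covered by \cite{Has24,BD,RS1,RS2,AHTV,Sin}.
\end{exam}

\subsection{Three types of twisted K3 surfaces}\label{subsect:types}
Let $\wH$ be the Mukai lattice with a Hodge structure of K3 type, and $N$ its lattice of Hodge classes. A \emph{frame} is a triple $(p,f,e)$ in $N$ with $p$ primitive and
$$p^2=p\cdot f=0,\qquad f^2=6,\qquad p\cdot e=2.$$
Then $p^\perp/\bZ p$ is the second cohomology of a K3 surface $S$, quasi-polarized by $f$. Pairing with $e$ modulo two defines $w\in H^2(S,\bZ/2\bZ)$, and hence $\alpha\in\Br(S)[2]$. Projection identifies $N^\perp$ with the kernel of $\alpha:T(S)\ra\bZ/2\bZ$. Thus $(S,f,\alpha)$ \emph{depends only on $p$ and $f$}. As $\Pic(S)=(p^\perp\cap N)/\bZ p$, there are two possibilities:
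\begin{equation}\label{eqn:disc}
\begin{array}{lll}
p\cdot N=\bZ,&\alpha=0,&|\disc\Pic(S)|=|\disc N|;\\
p\cdot N=2\bZ,&\alpha\ne0,&|\disc\Pic(S)|=|\disc N|/4.
\end{array}
\end{equation}

We use three types of frames (cf.~\cite{vGK}):
\begin{enumerate}
\item[(I)] $e\cdot f$ is odd and $e^2\equiv2\pmod 4$;
\item[(II)] $e\cdot f$ is odd and $e^2=0$;
\item[(III)] $e\cdot f=e^2=0$ and $e$ is primitive.
\end{enumerate}
In type III the triple $(e,f,p)$ is also a frame, and we denote its twisted K3 surface by $(S',f',\alpha')$.

We call $(S,\alpha)$ \emph{very general} of its type if the Hodge structure is very general subject to $p,f,e\in N$. Then $N=\left<p,f,e\right>$ has discriminant $\pm24$, $\Pic(S)=\bZ f$, $S$ is good, and $\alpha\ne0$. In types I and II the discriminant group is cyclic, so $T(S)$ is the only overlattice of index two of $N^\perp$. A sextic K3 surface of Picard rank one is determined by $T(S)$. So in these two types the Hodge structure $N^\perp$ determines $(S,\alpha)$.

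The Mukai lattice of a cubic fourfold contains Hodge classes $\lambda_1,\lambda_2$ with $\lambda_i^2=2$ and $\lambda_1\cdot\lambda_2=-1$. Their orthogonal complement is the primitive cohomology with the sign of the form reversed \cite{AT}. For $X$ in $\cC_{24}$,
\begin{equation}\label{eqn:frame}
p=2\lambda_1+\varpi,\qquad f=\lambda_1+2\lambda_2,\qquad e=-\lambda_2
\end{equation}
is a frame of type I. For very general $X$ it gives the twisted K3 surface of \cite[\S2.2]{Has24}, by the uniqueness just noted.

\begin{prop}\label{prop:I}
Let $X$ be very general in $\cC_{24}$. Then $X\sim Y(S,\alpha,\ell)$ for general $\ell$.
\end{prop}

\begin{prop}\label{prop:II}
Let $(S,\alpha)$ be very general of type II. There is a point $\gamma\in Q$ such that $Y(S,\alpha,\ell)$ is rational for a general line $\ell$ through $\gamma$.
\end{prop}

\begin{prop}\label{prop:III}
Let $(S,\alpha)$ be very general of type III. Then $Y(S,\alpha,\ell)\sim Y(S',\alpha',\ell')$ for general $\ell$ and $\ell'$.
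\end{prop}

The following observation will serve in the first two proofs.

\begin{lemm}\label{lemm:adjoint}
Let $S_1\subset Q$ be an integral cubic section birational to a K3 surface $S$ with $\Pic(S)=\bZ f$ and $f^2=6$. Then $S_1$ is $S$, embedded by $f$.
\end{lemm}
\begin{proof}
The dualizing sheaf of $S_1$ is trivial and a resolution has $p_g=1$. So the adjoint ideal is trivial, and $S_1$ is normal with Du Val singularities. Its minimal resolution is $S$, which has no $(-2)$-curves.
\end{proof}

\subsection{Rationality proof}
We deduce Theorem~\ref{theo:main} from the three propositions.

Suppose (2) fails. Over $\bZ_2$ the lattice $N$ is the orthogonal sum of $\left<\lambda_1,\lambda_2\right>$ and a lattice whose squares are divisible by four. The quadratic form $x^2/2$ on $N/2N$ then contains no hyperbolic plane. But (3) forces $N$ to contain a hyperbolic plane \cite{AT}. This proves $(3)\Rightarrow(2)$.

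Now assume (2). Deform $X$, keeping $\varpi$ and $M$ algebraic. Rationality specializes, and so does the existence of a hyperbolic plane in $N$. We may therefore assume that $A_0(X)$ has rank two. Choose a basis $\varpi,M$ with intersection matrix
$$\begin{pmatrix}8&a\\a&s\end{pmatrix},\qquad0\le a\le4.$$
Condition (2) says that $a$ is odd or $s\equiv2\pmod4$. Keep $p$ and $f$ as in (\ref{eqn:frame}). In $N$ we have $M^2=-s$ and
$$M\cdot p=-a,\qquad\lambda_1\cdot p=4,\qquad\lambda_2\cdot p=-2.$$
There are three cases.
\begin{enumerate}
\item[(i)] If $a$ is odd then $p\cdot N=\bZ$ and $\alpha=0$.
\item[(ii)] If $a=0$ or $4$ then $M-\lambda_2+\frac a4\lambda_1$ has square divisible by four. Adding a multiple of $p$ gives a class $e$ such that $(p,f,e)$ is a frame of type II.
\item[(iii)] If $a=2$ then $M+\lambda_1$ has square divisible by four. Adding a multiple of $p$ gives a frame $(p,f,e)$ of type III. Since $e\cdot\lambda_2$ is odd, $\alpha'=0$.
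\end{enumerate}
In each case $p$ or $e$ is isotropic and pairs to $1$ with some element of $N$. So $N$ contains a hyperbolic plane, which proves (3).

\begin{lemm}\label{lemm:good}
The surface $S$ is good, and so is $S'$ in case (iii). In case (ii), a general line through any given point $\gamma\in Q$ is good.
\end{lemm}
\begin{proof}
By \cite{SD}, a sextic K3 surface that is not good has a class $D$ with $(D^2,D\cdot f)$ equal to $(-2,0)$, $(0,1)$, $(0,2)$, or $(0,3)$. In Picard rank two this forces $|\disc\Pic|\in\{1,4,9,12\}$.

Put $d=\disc A(X)=|\disc N|$ and $\epsilon=8s-a^2$. If all Hodge classes have degree divisible by three then $d=3\epsilon$. Otherwise $d=\epsilon/3$, and $A(X)$ is unimodular at $3$. In case (i) we get $d\equiv5\pmod8$, which suffices. In the other cases $4\mid d$, and by (\ref{eqn:disc}) we must exclude $d\in\{4,12,16,36,48\}$. Smooth cubics are not special of discriminant $2$ or $6$ \cite{Has00}. So $s\ge6$ and $\epsilon\ge32$, which leaves only $d=16$. Then $(a,s)=(0,6)$ and one of $(h^2\pm M)/3$ is integral. With $h^2$ it spans a lattice of discriminant $2$, a contradiction.

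In case (ii), $\varpi\cdot N\subset4\bZ$. If $x\in N$ is orthogonal to $p$ then $x\cdot\lambda_1$ is even, and hence so is $x\cdot f$. Thus all curves on $S$ have even degree, and $S$ contains no lines. The lines through $\gamma$ sweep out a cone, which meets $S$ in a member of $|f|$. If this curve were nonreduced it would be $2D+D'$ for smooth conics $D,D'$, whereas $(f-2D)^2=-10$. So it is reduced, and a general line through $\gamma$ meets $S$ transversally away from $\gamma$. If $\gamma\in S$, at most two of these lines are tangent to $S$ there.
\end{proof}

Given a frame, consider the quotient of the period domain of $\left<p,f,e\right>^\perp$ by a small arithmetic group. Let $T$ be a connected \'etale neighborhood of our period point $0$. By the Torelli theorems we may assume that $T$ carries the family of good surfaces $(S_t,f_t,w_t)$. For the frame (\ref{eqn:frame}) it also carries the smooth cubics $X_t$, and in type III the good surfaces $(S'_t,f'_t,w'_t)$.

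Start with the frame (\ref{eqn:frame}). Proposition~\ref{prop:I} and Corollary~\ref{coro:spec}, applied over the space of good lines in the family, give
\begin{equation}\label{eqn:XY}
X\sim Y(S,\alpha,\ell)\quad\text{for every good line }\ell.
\end{equation}
In case (i) this is rational because $\alpha=0$. In case (iii), the same argument with the new frame and Proposition~\ref{prop:III} gives $Y(S,\alpha,\ell)\sim Y(S',0,\ell')$, which is rational.

In case (ii), use the frame of type II. The set of good $(t,\ell)$ with $Y(S_t,\alpha_t,\ell)$ rational is a countable union of closed subsets $G_i$ of the space of good lines. The points $(t,\gamma)$ such that all lines through $\gamma$ lie in the closure of $G_i$ form a closed subset of the family of quadrics. By Proposition~\ref{prop:II} one of these subsets dominates $T$. Being proper over $T$, it contains a point $(0,\gamma)$. Lemma~\ref{lemm:good} provides a good line $\ell$ through $\gamma$. Then $Y(S,\alpha,\ell)$ is rational, and so is $X$ by (\ref{eqn:XY}).\qed

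\section{Synthetic geometry of the cubics}\label{sect:syn}
In this section we prove Proposition~\ref{prop:I}.

\subsection{Differences of symmetric determinants}
Consider two symmetric $3\times3$ matrices with a common corner,
$$A=\begin{pmatrix}l&x\\x^T&t\end{pmatrix},\qquad A'=\begin{pmatrix}l'&x'\\x'^T&t\end{pmatrix},$$
and the cubic $\cX=\{\det A=\det A'\}\subset\bP^{10}$. Let $X=\cX\cap\bP(V)$ for a general six-dimensional subspace $V$.

\begin{lemm}\label{lemm:moduli}
The cubics $X$ are smooth and vary in a family of codimension at most one in moduli.
\end{lemm}
\begin{proof}
The Jacobian ideal $J$ of $\cX$ is generated by $\det l-\det l'$ and the other ten cofactors of $A$ and $A'$. So $I=J+(\det l)$ is the ideal of all $2\times2$ minors of both matrices. The identity $A\adj(A)=\det(A)\,\mathrm{Id}$ and its analogue for $A'$ give $(t,x,x')\det l\subset J$. Hence $\cX$ is singular only where both matrices have rank at most one, or where $t=x=x'=\det l-\det l'=0$. Both loci have dimension four, so $\bP(V)$ misses them and $X$ is smooth.

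The join of two Veronese surfaces in $\bP^{11}$ is arithmetically Cohen--Macaulay with $h$-vector $(1,6,9)$, and it is disjoint from $\bP(V)$. So $I|_V$ contains all cubic forms, and the cubic forms in $J|_V$ have codimension at most one. They are the first-order variations of the equation of $X$ as the linear map $V\ra\bC^{11}$ varies.
\end{proof}

On pairs of symmetric $2\times2$ matrices, consider the quadratic form $\kappa(m,m')=\det m-\det m'$ with polar form $\left<\,,\right>$. Put
$$\Theta=(xx^T-tl,\ x'x'^T-tl'),\qquad\text{so that}\quad\kappa(\Theta)=t(\det A-\det A').$$
We may parametrize $V$ by $(l,l')=\varphi(t,x,x')+z\Omega$, where $\varphi$ is a general linear map and $\kappa(\Omega)\ne0$. Let $Q=\{\kappa=0\}\subset\bP(\Omega^\perp)$. For $\Lambda=(m,m')\in\Omega^\perp$, the restriction of $\left<\Lambda,\Theta\right>$ to $V$ does not involve $z$. It is the quadric
$$B_\Lambda=x^T\adj(m)x-x'^T\adj(m')x'-t(b^Tx+b'^Tx'+ct)$$
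on $\bP^4$, where $b,b',c$ are general linear functions of $\Lambda$. For $\Lambda\in Q$ its discriminant is a constant multiple of
\begin{equation}\label{eqn:quintic}
\det m\cdot(4c\det m+b^Tmb-b'^Tm'b').
\end{equation}
The first factor defines a reduced divisor on $Q$. The second defines a cubic section $S_1$, which is integral by Bertini as $c$ varies.

For general $\Lambda\in S_1$, the quadric $B_\Lambda$ is a cone over the smooth quadric surface in which it meets $\{t=0\}$. The lines $\{x'=gx\}$, with $g\in\SL_2$ and $gmg^T=m'$, form a dense subset of one ruling of this surface. Let $C\dashrightarrow S_1$ be the conic bundle parametrizing this ruling.

\subsection{The scrolls}
\begin{prop}\label{prop:scroll}
The cubics $X$ are general members of $\cC_{24}$. If $X$ is very general, with twisted K3 surface $(S,\alpha)$, then $S_1=S$ and $C$ has class $\alpha$.
\end{prop}
\begin{proof}
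Let $G\subset\SL_3$ be the group of matrices with last row $(0,0,1)$. Then $G\times G$ acts on $\cX$, and $\cX$ contains the graph $\bL_g=\{A'=gAg^T\}$ of each $g\in G$.

The hyperplanes containing $V$ are $H_\Lambda=\{\left<\Lambda,(l,l')-\varphi\right>=0\}$. Take $\Lambda\in S_1$ general. Using $G\times G$, move the vertex of $B_\Lambda$ to $x=x'=0$ and make $m=m'$ antidiagonal. Then $H_\Lambda=\{l_{12}=l'_{12}\}$. The flags $V\subset H_\Lambda$ so obtained are dense in a Grassmann bundle over a single orbit, so we may treat $V$ as a general subspace of this hyperplane. Inside the hyperplane consider the spaces
$$\bL_r=\{x_1'=rx_1,\ x_2=rx_2',\ l'_{11}=r^2l_{11},\ l_{22}=r^2l'_{22}\},\qquad r\in\bP^1.$$
For $r\ne0,\infty$ this is the graph of $\operatorname{diag}(r,r^{-1},1)$, and $r$ is a coordinate on the fiber of $C$ over $\Lambda$.

The $\bL_r$ sweep out the image in $\bP^9$ of
$$\bP(\cO_{\bP^1}^2\oplus\cO_{\bP^1}(-1)^2\oplus\cO_{\bP^1}(-2)^2).$$
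This map is an embedding away from $x=x'=0$. On that locus it identifies $r$ with $-r$, and its image is the four-dimensional quadric $l_{11}l_{22}=l'_{11}l'_{22}$. At a general point of this quadric, the tangent spaces of the two branches meet exactly in the tangent space of the quadric. Cutting with $\bP(V)$, which has codimension four, we obtain a rational sextic scroll $T\subset X$ with two transverse double points.

The double point formula \cite[\S7]{HT}, evaluated on the normalization, gives
$$T\cdot T=6h^2+3hK+K^2-c_2+2\cdot2=36-24+8-4+4=20.$$
So $\left<h^2,T\right>$ has discriminant $24$. It is saturated because discriminant $6$ does not occur. With Lemma~\ref{lemm:moduli}, this proves the first assertion.

The map $(\Lambda,r)\mapsto\bP(V\cap\bL_r)$ from $C$ to the variety of lines $F_1(X)$ is generically injective. Indeed, this line is a general line in a graph $\bL_g$. The pointwise stabilizer in $\SL_3$ of a general pencil of symmetric matrices has order four and meets $G$ trivially. So the line determines $g$, and hence $H_\Lambda=V+\bL_g$.

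We now use the description of $F_1(X)$ for very general $X$ in \cite[\S2.2]{Has24}, which rests on \cite{BM}; see also \cite[\S4]{vGK}. The curves of lines sweeping out surfaces of class $2h^2\pm\varpi$ span two extremal rays. The exceptional locus of each ray is a $\bP^1$-fibration over $S$ with Brauer class $\alpha$. Since $[T]=2h^2\pm\varpi$, the threefold $C$ maps birationally onto one of these divisors, taking fibers to fibers. We conclude by Lemma~\ref{lemm:adjoint}.
\end{proof}

\subsection{The del Pezzo fibration}
For a general line $\ell'\subset Q$, the base locus $W_{\ell'}\subset\bP^4$ of the pencil $\{B_\Lambda\}_{\Lambda\in\ell'}$ is smooth, because (\ref{eqn:quintic}) is reduced. One family of planes on the quadric fourfold $\{\kappa=0\}$ is the closure of the family of graphs $\{(m,gmg^T)\}$ with $g\in\SL_2/\pm1$. Intersection with $\Omega^\perp$ identifies this family with $F_1(Q)$. Write $P_{\ell'}$ for the plane containing $\ell'$.

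If $P_{\ell'}$ is the graph of $\pm g$ then $W_{\ell'}$ contains the skew lines
$$\{t=0,\ x'=\pm gx\}.$$
For $\Lambda\in\ell'\cap S$ they belong to the ruling $C$, and the vertex of $B_\Lambda$ is outside their span $\{t=0\}$. By Lemma~\ref{lemm:quartic} and Proposition~\ref{prop:scroll}, the family of the $W_{\ell'}$ over a general plane $\Pi_\ell$ is birational to $Y(S,\alpha,\ell)$.

Let $X^\circ=X\setminus\{t=0\}$. On $X^\circ$ the vector $\Theta$ is isotropic, and it is nonzero because $X$ avoids the singularities of $\cX$. Consider
$$\cJ=\{(q,\ell')\in X^\circ\times F_1(Q):\Theta(q)\in P_{\ell'}\}.$$
Its fibers over $X^\circ$ are lines in $F_1(Q)$. So the preimage in $\cJ$ of a general plane $\Pi_\ell$ is birational to $X$; it is irreducible by Bertini.

On the other hand, take a point of $W_{\ell'}$ with $t\ne0$. As $z$ varies, $\Theta$ moves in the direction $\Omega$ inside the four-dimensional space $\ell'^\perp$. Here $P_{\ell'}$ corresponds to a hyperplane of $\ell'^\perp$ not containing $\Omega$. So exactly one value of $z$ gives $\Theta\in P_{\ell'}$, and the resulting point lies on $X^\circ$. The fiber of $\cJ$ over $\ell'$ is therefore $W_{\ell'}\setminus\{t=0\}$. This proves Proposition~\ref{prop:I}.\qed

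\section{K3 surfaces of genus thirteen}\label{sect:13}
Here we prove Proposition~\ref{prop:II}. For a very general frame of type II, the isotropic class $e$ satisfies $e\cdot N=\bZ$. So $N$ is the sum of a hyperbolic plane and $\left<24\right>$, and $N^\perp=T(\Sigma)$ for a very general K3 surface $(\Sigma,h)$ of degree $24$.

\subsection{Mukai's model}\label{subsect:Mukai}
Let $V$ now have dimension seven, and fix a volume form on it. We identify a subspace $U\subset V$ with its Pl\"ucker vector. By \cite{Muk06},
$$\Sigma=\{U\in\Gr(3,V):\omega_b|_U=0\text{ for all }b,\ \ \sigma\wedge U=0\}$$
for a general pencil of two-forms $\omega_b$, $b\in\bC^2$, and a general $\sigma\in\bigwedge^3V$. Moreover, the dual tautological bundle $\cU^\vee$ on $\Sigma$ is simple with Mukai vector $(3,h,4)$. As it is globally generated and $\Pic(\Sigma)=\bZ h$, it is slope stable.

The rule $b^2\mapsto\omega_b\wedge\omega_b$ defines a linear map $\Sym^2\bC^2\ra\bigwedge^4V^\vee=\bigwedge^3V$. Let $\sigma_c$ be the translate of $\sigma$ by the image of $c$. All the $\sigma_c$ define the same surface $\Sigma$.

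Compactify $\Sym^2\bC^2$ to a smooth quadric $Q$ by $c\mapsto[1:c:\disc(c)]$. The boundary is a cone swept out by lines $\ell_b$ through $\gamma=[0:0:1]$. The general lines meeting $\ell_b$ are the closures of the affine lines $c+\bC b^2$.

A trivector $\tau$ defines a quadratic form
$$B_\tau(\lambda)=\iota_\lambda\tau\wedge\iota_\lambda\tau\wedge\tau$$
on $V^\vee$. Up to a constant, this is the Pfaffian of $\iota_\lambda\tau\in\bigwedge^2\ker\lambda$. Classically $\det B_\tau=\Delta(\tau)^3$, where $\Delta$ is the irreducible invariant of degree seven.

Fix general $b$ and $c$, let $k$ span the kernel of $\omega_b$, and put $\tau_t=\sigma_{c+tb^2}$. The trivector $\omega_b\wedge\omega_b$ is the product of $k$ and a nondegenerate bivector on $V/k$. So the image of $\tau_t$ in $\bigwedge^3(V/k)$ is independent of $t$. Being general, it is a sum $e_{123}+e'_{123}$ of two decomposable trivectors, unique up to order. Changing the lifts of the $e_i$ and $e_i'$ to $V$ removes the terms $k\wedge e_{ij}$ and $k\wedge e'_{ij}$. After diagonalizing the remaining pencil of $3\times3$ matrices, we get
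$$\tau_t=e_{123}+e'_{123}+k\wedge\sum_{i=1}^3(t-t_i)\,e_i\wedge e_i',$$
with the $t_i$ distinct and with lifts depending on $t$. In dual coordinates, and up to constants,
\begin{equation}\label{eqn:pencil}
B_{\tau_t}|_{k^\perp}=\sum(t-t_i)x_ix_i',\qquad\Delta(\tau_t)=\prod(t-t_i).
\end{equation}
Thus the function $\Delta(\sigma_c)$ has a pole of order three along the boundary of $Q$, and its zeros form a reduced cubic section $S_1\subset Q$.

For $t=t_1$ the form $B_{\tau_t}$ has rank four, with radical $\left<e_2,e_3,e_2',e_3'\right>^\perp$. As $\lambda$ runs through the radical, $\iota_\lambda\tau_t$ runs through the span of
$$e_{23},\qquad e'_{23},\qquad(t_1-t_2)\,e_2\wedge e_2'+(t_1-t_3)\,e_3\wedge e_3'.$$
The decomposable members form a smooth conic. Their kernels form the ruling of the quadric (\ref{eqn:pencil}) whose members include the spaces through $\{x=0\}$ and $\{x'=0\}$. These conics give a conic bundle $C\dashrightarrow S_1$.

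The union of these conics over $\{\Delta=0\}$ has dimension $35$. It is therefore dense in the irreducible variety of all $(\tau,[\lambda])$ with $\iota_\lambda\tau$ decomposable, which has dimension $6+9+20$. So at a general point $(c,\lambda)$ of any component of $C$, the data $(\omega,\sigma_c,\lambda)$ are general subject to $\iota_\lambda\sigma_c$ being decomposable.

\subsection{Identifying the twisted K3 surface}\label{subsect:identify}
Let $\lambda\in V^\vee$ be such that the pencil has three distinct degenerate members on $\ker\lambda$. Their kernels give a decomposition $\ker\lambda=V_1\oplus V_2\oplus V_3$ into planes. The three-dimensional subspaces of $\ker\lambda$ isotropic for the pencil are the $U=u_1\wedge u_2\wedge u_3$ with $u_i\in V_i$.

Decompose $\eta=\iota_\lambda\sigma_c$ into components $\eta_{ii}\in\bigwedge^2V_i$ and $\eta_{ij}\in V_i\otimes V_j$. On $V_i$ the form $\omega_b$ is $a_i(b)$ times a fixed area form, where $a_1,a_2,a_3$ are pairwise independent linear forms. Adding $b^2$ to $c$ leaves the $\eta_{ij}$ with $i\neq j$ unchanged, and adds a multiple of $a_j(b)a_k(b)$ to $\eta_{ii}$. Hence $(\eta_{11},\eta_{22},\eta_{33})$ are affine coordinates for $c$. Finally,
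\begin{equation}\label{eqn:three}
\eta\wedge U=0\quad\Longleftrightarrow\quad\eta_{ij}\wedge u_i\wedge u_j=0\text{ for all }i<j.
\end{equation}

\begin{prop}\label{prop:identify}
We have $S_1=S$, and $C$ has class $\alpha$.
\end{prop}
\begin{proof}
The moduli space of stable sheaves on $\Sigma$ with Mukai vector $(2,h,6)$ is a sextic K3 surface. The obstruction to a universal sheaf is a Brauer class of order two with kernel $T(\Sigma)$ \cite{Muk87,Cal}. By \S\ref{subsect:types}, this twisted K3 surface is $(S,\alpha)$.

Each such sheaf $E$ is locally free, with $\chi(\cU^\vee,E)=2$ and $\Hom(E,\cU^\vee)=0$. A nonsplit extension $0\ra\cU^\vee\ra E'\ra E\ra0$ would be stable, since a destabilizing stable subsheaf would have slope at least $1/2$ and would split it. But $v(E')^2=-4$. Hence $\Ext^1(E,\cU^\vee)=0$, and the lines $\bP\Hom(\cU^\vee,E)$ form a $\bP^1$-bundle $\bP\ra S$ with class $\alpha$.

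Let $(c,\lambda)$ be a general point of a component of $C$. Write $\sigma_c=e_0\wedge\eta+\sigma'$ with $\lambda(e_0)=1$ and $\sigma'\in\bigwedge^3\ker\lambda$. Here $\sigma'$ is general and $\eta=\xi\wedge\xi'$ is a general decomposable bivector. The components of $\xi$ and $\xi'$ identify each $V_i$ with $\bC^2$, and (\ref{eqn:three}) then defines the diagonal in $(\bP^1)^3$. On this twisted cubic, $\sigma'\wedge U=0$ cuts out three reduced points. This is the zero scheme of the section $\lambda$ of $\cU^\vee$ on $\Sigma$.

It follows that $E=(\cU^\vee/\cO\lambda)^{\vee\vee}$ has Mukai vector
$$(3,h,4)-(1,0,1)+(0,0,3)=(2,h,6).$$
It is stable because $\cU^\vee$ is. We obtain a rational map $C\dashrightarrow\bP$, and we claim it is generically injective. The homomorphism $\cU^\vee\ra E$ determines the three zeros, which span $\ker\lambda$. In turn $\lambda$ determines $c$. Indeed, as $c$ varies, $\eta$ is a symmetric $3\times3$ matrix in $\bigwedge^2\bC^2\otimes\Sym^2\bC^3$ with fixed nonzero off-diagonal entries, and only one choice of diagonal gives rank one.

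So $C$ is irreducible and birational to $\bP$. Conics go to fibers, since $S$ is not uniruled. Now apply Lemma~\ref{lemm:adjoint}.
\end{proof}

\subsection{A rational parametrization}
Fix a general $b$ and a general vector $n\in V$. Put $\bA^2=\Sym^2\bC^2/\bC b^2\subset\Pi_{\ell_b}$ and $\bP^4=\bP(\left<k,n\right>^\perp)$, and consider
$$\cY=\{(a,\lambda)\in\bA^2\times\bP^4:\Pf(\iota_\lambda\sigma_c)=0\text{ for all }c\in a\}.$$
By (\ref{eqn:pencil}), its general fiber over $\bA^2$ is a general hyperplane section of a six-nodal intersection of two quadrics. This is a smooth surface, on which $\{x=0\}$ and $\{x'=0\}$ cut two skew lines. The vertices of the cones $t=t_i$ lie outside their span. By Lemma~\ref{lemm:quartic} and Proposition~\ref{prop:identify}, the component $Y\subset\cY$ dominating $\bA^2$ is birational to $Y(S,\alpha,\ell_b)$.

\begin{lemm}\label{lemm:component}
Any other component of $\cY$ has dimension less than four.
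\end{lemm}
\begin{proof}
For $\lambda\in k^\perp$, let $V_1$ be the two-dimensional kernel of $\omega_b$ on $\ker\lambda$. As $c$ moves in $a$, the bivector $\eta$ moves in the direction $\bigwedge^2V_1$. The Pfaffian vanishes along this line exactly when $\iota_\mu\eta=0$ for some nonzero $\mu\in(\ker\lambda/V_1)^\vee$. Indeed, at a bivector of rank four, the derivative of the Pfaffian is restriction to the kernel; for smaller rank both conditions hold.

Hence the total space of the $\cY$, as $(\sigma,n)$ varies, is the image of an affine bundle over the irreducible variety of all $(a,\lambda,\mu)$. So it is irreducible, of relative dimension four over the space of all $(\sigma,n)$. The other components lie in a proper closed subset of it.
\end{proof}

In Kronecker normal form, $V$ has a basis $f_0,\dots,f_3,g_0,g_1,g_2$ in which the pencil is spanned by
$$\omega_b=\sum_{i=0}^2f_i^*\wedge g_i^*,\qquad\sum_{i=0}^2f_{i+1}^*\wedge g_i^*.$$
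Then $k=f_3$, and the kernels of the members of the pencil trace a twisted cubic in $\left<f_0,\dots,f_3\right>$. For $y\in\bA^6$, the subspace $U(y)$ spanned by
$$U_i=g_i+\sum_{j=0}^3y_{i+j}f_j,\qquad i=0,1,2,$$
is isotropic for the pencil. Impose the two equations
\begin{equation}\label{eqn:Hankel}
\sigma\wedge U(y)\wedge k=0,\qquad\sigma\wedge U(y)\wedge n=0.
\end{equation}
The first does not involve $y_5$ and has degree one in $y_4$. The second has degree one in $y_5$. The leading coefficients are $\sigma\wedge U_0\wedge U_1\wedge f_2\wedge k$ and $\sigma\wedge U_0\wedge U_1\wedge k\wedge n$. For given $y$ and general $n$, these coefficients and the equations (\ref{eqn:Hankel}) are four independent linear forms in $\sigma$. So the solutions with nonzero leading coefficients form a nonempty open subset $Y'\subset\bA^4$, with coordinates $y_0,\dots,y_3$. For $y\in Y'$ general, $(\sigma,n,y)$ is a general point of an irreducible variety of solutions of (\ref{eqn:Hankel}).

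Put $U=U(y)$ and $\lambda=\sigma\wedge U\in\bigwedge^6V=V^\vee$. This defines a rational map $Y'\dashrightarrow\bP^4$. The covector $\lambda$ is general among those vanishing on $U$ and $k$. So it vanishes at three distinct points of the twisted cubic, and \S\ref{subsect:identify} applies, with $k\in V_1$. The bivector $\eta$ is general subject to $\eta\wedge U=0$. In particular the $\eta_{ij}$ are nondegenerate. In (\ref{eqn:three}), $u_1$ therefore determines $u_2$ and $u_3$ and satisfies a nontrivial quadratic equation. Thus $Y'\dashrightarrow\bP^4$ is dominant of degree at most two.

We claim that this map factors through $\cY$. Let $\mu_i\in V_i^\vee$ annihilate $u_i$. Since $\eta\wedge U=0$, we can write $\iota_{\mu_i}\eta=\sum_j\nu_{ij}u_j$. The entries $\nu_{ij}$ with $i\ne j$ are nonzero and independent of $c$, while $(\nu_{22},\nu_{33})$ are coordinates on $\bA^2$. For $\mu=\nu_{31}\mu_2-\nu_{21}\mu_3$ we have
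$$\iota_\mu\eta=(\nu_{31}\nu_{22}-\nu_{21}\nu_{32})u_2+(\nu_{31}\nu_{23}-\nu_{21}\nu_{33})u_3.$$
This vanishes for exactly one $a\in\bA^2$, and then $(a,\lambda)\in\cY$.

By Lemma~\ref{lemm:component} we obtain dominant maps
$$Y'\dashrightarrow Y\dashrightarrow\bP^4$$
whose composite has degree at most two. One of them is birational, so $Y$ is rational. This proves Proposition~\ref{prop:II}.\qed

\section{Twisted sheaves and the second fibration}\label{sect:twist}
Finally we prove Proposition~\ref{prop:III}. Let $(S,\alpha)$ be very general of type III. Sheaves on $S$ and $S'$ are understood to be twisted.

\subsection{Moduli spaces}
Identify $\wH$ with the twisted Mukai lattice of $S$, with $p$ the class of a point and $f$ ample. Write $(r,c,n)$ for the class $-re+cf+np$. It has rank $2r$, slope proportional to $c/r$, and square $6c^2-4rn$. All ranks are even. So torsion-free sheaves of rank two are slope stable, and nonzero homomorphisms between them are injective.

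We use the following facts from \cite{Yos}. Stable sheaves have square at least $-2$. There is a unique stable sheaf $\cE$ of class $(1,1,2)$. The stable sheaves $\cP_y$ of class $(1,0,0)$ are parametrized by $y\in S'$, and the universal sheaf gives an equivalence
$$\Phi:D^b(S,\alpha)\ra D^b(S',\alpha'),\qquad\Phi(F)|_y=\mathrm R\!\Hom(\cP_y,F)[1].$$
The bound on squares shows that $\cE$ and $\cP_y$ are locally free. We have $\Phi(\cP_y)=\cO_y[-1]$ and $\Phi(\cO_s)=\cP'_s[1]$, where $\cP'_s$ has class $(1,0,0)$ on $S'$. The roles of $S$ and $S'$ are symmetric.

Let $\cM$ and $\cM'$ be the moduli spaces of torsion-free sheaves of class $(1,1,-1)$ on $S$ and $S'$. A sheaf $F\in\cM$ has colength at most three in its double dual, with equality exactly when the double dual is $\cE$.

\begin{lemm}\label{lemm:FM}
The functor $\Phi$ induces an isomorphism $\cM\simeq\cM'$, and $\Hom(\cP_y,F)=\operatorname{Tor}_1(\Phi(F),\cO_y)$ for $F\in\cM$.
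\end{lemm}
\begin{proof}
Suppose there are nonzero maps $\cP_{y_i}\ra F$ for $k\ge2$ distinct points $y_i$. The sum of their images has slope greater than zero, so it has finite colength $j$ in $F$. The kernel of $\bigoplus\cP_{y_i}\ra F$ has class $(k-1,-1,j+1)$. It is stable, because a saturated destabilizing subsheaf would have slope zero and so be a sum of some of the $\cP_{y_i}$. Hence $6-4(k-1)(j+1)\ge-2$, and $k\le3$.

Also $\Ext^2(\cP_y,F)=0$, by slopes. So $\Phi(F)$ is locally the cokernel of a map of vector bundles that is injective on all but finitely many fibers. It is therefore a torsion-free sheaf, of class $(1,\pm1,-1)$, and the formula for $\operatorname{Tor}_1$ follows.

A nonsplit extension $0\ra F\ra F_1\ra\cO_s\ra0$ transforms into
\begin{equation}\label{eqn:Hecke}
0\ra\cP'_s\ra\Phi(F)\ra\Phi(F_1)\ra0.
\end{equation}
This shows that the sign is positive, and that $\Phi(F_1)$ is supported on a curve in $|f'|$. The same argument applies to the inverse functor.
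\end{proof}

For $F\in\cM$, let $z(F)$ be the zero-cycle on $S'$ underlying $\Phi(F)^{\vee\vee}/\Phi(F)$. The Gieseker--Uhlenbeck morphism $u$ of $\cM'$ is a morphism with connected fibers to a projective variety. It contracts exactly the curves along which $\Phi(F)^{\vee\vee}$ and $z(F)$ are constant; see \cite[\S8]{BM} for the twisted case.

\subsection{A sixfold with two fibrations}
Apply \S\ref{subsect:Weil} to $\bP(\cE)$ and the cover $Z\ra F_1(Q)=\bP^3$, which is finite because $S$ contains no lines. We obtain a smooth sixfold $\rho:\cR\ra\bP^3$. It is rationally connected, and its Picard group is generated by $H$ and $D=\rho^*\cO(1)$.

A point of $\cR$ is a collinear subscheme $\xi\subset S$ of length three, together with a submodule of $\cE|_\xi$ of colength three. The preimage $F\subset\cE$ of the submodule determines this point. So we have an injective morphism $\cR\ra\cM$. Define $\rho':\cR'\ra F_1(Q')$ and $\cR'\ra\cM'$ in the same way.

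A general line in $F_1(Q)$ is a ruling of a hyperplane section of $Q$. It cuts out a pencil $\pi:C\ra\bP^1$ of degree three on a smooth curve $C\in|f|$ of genus four. By Nagata's theorem \cite{Nag}, $\cE|_C$ is a twist of an extension
$$0\ra\cO_C\ra\cE_C\ra\cT\ra0,\qquad\deg\cT\le4.$$
Let $\cN$ be the corresponding quotient of $\cE$. The kernel of $\cE\ra\cN$ has class $(1,0,n)$ and square $2\deg\cT-8$. This square is divisible by four and at least $-2$. So $\deg\cT=4$, and the kernel is some $\cP_y$.

The sheaves $F_\xi=\ker(\cE\ra\cN|_\xi)$ form a section $\Gamma\subset\cR$ over our line. They are extensions of the fixed sheaf $\cN(-\xi)$ by $\cP_y$. Their transforms are thus kernels of maps from a fixed sheaf onto $\cO_y$, so $u$ contracts $\Gamma$. Normalize $H$ by $H\cdot\Gamma=0$.

\begin{lemm}\label{lemm:numbers}
We have $K_{\cR}=-2H-2D$, $\deg\cL=\deg\cW=4$, and $H^4D^2=0$.
\end{lemm}
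\begin{proof}
For a line bundle $\cT$ on $C$ we have $\deg\pi_*\cT=\deg\cT-6$. The relative tangent bundle of $\rho$ along $\Gamma$ is $\pi_*\cT$. So $-K_\cR\cdot\Gamma=4-2=2$, which gives the first formula.

Over our line, $\cW=\Nm(\cE_C)$ and $\cL=\Nm(\cT)=\cO(4)$. The bundle $\cW$ is filtered with quotients
$$\cO,\qquad\pi_*\cT,\qquad\pi_*(\cT^{-1})\otimes\cL,\qquad\cL,$$
of degrees $0,-2,2,4$. The fourfold over the line has canonical class $-2H$. Its Hilbert polynomial $\chi(mH)$ is invariant under $m\mapsto-2-m$, and by (\ref{eqn:push}) it takes the values $0$ and $1$ at $m=-1$ and $0$. Hence $\chi(H)=4+H^4D^2/2$. But $\chi(H)=\chi(\bP^1,\cW^\vee)=4$.
\end{proof}

The pullback to $\cR$ of an ample class under $u$ vanishes on $\Gamma$, so it is a multiple of $H$. Since $H^4D^2=0$ and $H$ is ample on the fibers of $\rho$, the fourfold over a general line has the same image under $u$ as each of its fibers. Any two general points of $\bP^3$ lie on such a line. Therefore
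\begin{equation}\label{eqn:image}
u(\cR)=u(\rho^{-1}(\xi))\quad\text{for general }\xi.
\end{equation}
In particular, the fibers of $u|_\cR$ have dimension at least three.

\begin{lemm}\label{lemm:threepoints}
For general $F\in\cR$ the cycle $z(F)$ consists of three distinct points. These cycles form a threefold $\cB\subset\Sym^3S'$, and their supports sweep out $S'$. The general fiber of $u|_\cR$ is $(\bP^1)^3$.
\end{lemm}
\begin{proof}
A nonsplit extension of $\cE$ by $\cP_y$ would be stable of square $-10$. So $\dim\Hom(\cP_y,\cE)=\chi(\cP_y,\cE)=4$ for all $y$. Let $\cI$ be the variety of triples $(y,[\psi],\xi)$, where $\psi:\cP_y\ra\cE$ degenerates along a smooth curve and $\xi$ is a collinear divisor of degree three on that curve. It is nonempty by the construction of $\Gamma$. It has dimension $2+3+1=6$, and its components dominate $S'$. Sending a triple to $F=\ker(\cE\ra\operatorname{coker}\psi|_\xi)$ defines a map $\cI\ra\cR$, and $y\in z(F)$ by Lemma~\ref{lemm:FM}.

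Suppose the general $z(F)$ has a multiple point. This point is unique, so it defines a rational map $\cR\dashrightarrow S'$. The image lies in a curve, since $\cR$ is rationally connected. By semicontinuity, $z(F)$ has a multiple point on this curve for every $F\in\cR$. For a general triple in $\cI$, the point $y$ is off the curve, and so is a simple point of $z(F)$. Then $\Hom(\cP_y,F)$ is one-dimensional, so $\cI\ra\cR$ is generically finite and hence dominant. But now the simple point of $z(F)$ defines a dominant map $\cR\dashrightarrow S'$, which is impossible.

So the general $z(F)$ consists of $j\le3$ distinct points. The fiber of $u$ through $F$ is then $(\bP^1)^j$. By (\ref{eqn:image}) we have $j=3$, and the whole fiber lies in $\cR$. As the double dual is fixed, $\cB$ has dimension three. Every $z(F)$ with $F\in\cR$ lies in the closure of $\cB$, so the supports sweep out $S'$.
\end{proof}

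\begin{prop}\label{prop:two}
The functor $\Phi$ induces an isomorphism $\cR\simeq\cR'$, under which $D'=H$ and $H'=D$.
\end{prop}
\begin{proof}
We first show that the general $\xi'\in\cB$ is collinear. Let $F\in\cR$ be general and $s$ one of its three singular points. Let $F_1\supset F$ be obtained by removing the singularity at $s$, and let $C'(F,s)\in|f'|$ be the support of $\Phi(F_1)$. By (\ref{eqn:Hecke}) this curve contains $z(F)$. It stays constant as $F$ moves along the line $\bP(F_1|_s)$ in its fiber of $\rho$.

Let $R'\simeq(\bP^1)^3$ be the fiber of $u$ over $\xi'$. It dominates $\bP^3$ by (\ref{eqn:image}). The triple cover $R'\times_{\bP^3}Z$ of $R'$ is irreducible, since a rational section would make $S$ unirational. We claim that $C'(F,s)$ is not constant on this cover. If it were, it would depend only on $z(F)$. It would then be constant along all three rulings of a general fiber of $\rho$, and hence constant by (\ref{eqn:image}). This contradicts Lemma~\ref{lemm:threepoints}.

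Suppose $\xi'$ spans a plane. By the claim, $C'(F,s)$ is a general member of the pencil of hyperplane sections through this plane. The plane is not a tangent plane of $S'$, because the triples contained in tangent planes form a family of dimension two. So $C'(F,s)$ is a smooth canonical curve. As $F$ moves along $\bP(F_1|_s)$, the cycle $z(F)$ moves, by (\ref{eqn:image}), in a rational family of divisors of degree three on this curve. By Riemann--Roch it is collinear, a contradiction.

Thus the sixfolds $\cR$ and $\cR'$ have the same image in $\cM\simeq\cM'$, and both are its normalization. As $D'$ vanishes on $\Gamma$, it is a multiple of $H$. Likewise $D$ is a multiple of $H'$. Comparing $K_\cR=-2H-2D$ with $K_{\cR'}=-2H'-2D'$ finishes the proof.
\end{proof}

\subsection{Application to the fourfolds}
For general lines $\ell$ and $\ell'$, put $\Pi=\Pi_\ell$, $\Pi'=\Pi_{\ell'}$, and
$$Y=\rho^{-1}(\Pi)\cap\rho'^{-1}(\Pi').$$
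This is a smooth connected fourfold. By Proposition~\ref{prop:two}, its generic fiber over either plane is a smooth divisor of type $(1,1,1)$ in the corresponding Weil restriction. Proposition~\ref{prop:III} follows once we show that both generic fibers contain a pair. By symmetry we treat the fiber over $\Pi$.

Applying (\ref{eqn:push}) to $\rho'$, and using Serre duality on $\cR$, we find
$$\chi(H-D)=\chi(D'-H')=0,\qquad\chi(H-2D)=\chi(-3D')=0.$$
Hence $\chi(\Pi,\cW^\vee(-1))=0$. Restriction to a line then gives
$$\chi(\Pi,\cW^\vee(-2))=\deg\cW=4.$$
The bundle $\cW^\vee(-2)|_\Pi$ has no sections, because $H-2D$ is negative on the curves in fibers of $\rho'$, and such curves cover $\rho^{-1}(\Pi)$. By Serre duality on $\Pi$,
$$h^0(\Pi,\cW(-1))\ge4.$$

Let $\theta\in H^0(\cW^\vee)$ be the equation of $\Pi'$. Every $v\in H^0(\Pi,\cW(-1))$ satisfies $\theta(v)=0$, for degree reasons. Since $\cL=\cO(4)$, the covariant $v^\dagger$ is a section of $\cW(1)$, and $\theta(v^\dagger)$ is a linear form on $\Pi$. Its vanishing amounts to three cubic equations in at least four variables. Choose a nonzero solution $v$.

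We claim that $\delta(v)\ne0$. Otherwise $\phi_v$ is nilpotent over $\bC(S)$. If it is nonzero, its kernel is a rational point on the conic of class $\alpha$. If it is zero, one of the three flattenings of the array $v$ has rank one, and by Galois conjugation all three do. Then $v$ is a rational point of the Weil restriction. Either way $\alpha=0$, which is false.

So the eigenlines of $\phi_v$ form a pair. Its secant line is spanned by $v$ and $v^\dagger$, and thus lies in $\{\theta=0\}$. Therefore
$$Y(S,\alpha,\ell)\sim Y\sim Y(S',\alpha',\ell').$$
This proves Proposition~\ref{prop:III} and completes the proof of Theorem~\ref{theo:main}.\qed

\end{document}
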